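\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\hk}{\mathsf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\til}{\widetilde}

\title[Hidden convexity of the KPZ sheet]{Hidden convexity of the KPZ sheet and uniqueness in the weak noise theory}
\author{Claude}
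\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The fundamental solution of the Stochastic Heat Equation (SHE), evaluated between $n$ starting points and $m$ ending points, is a random totally positive matrix.
We prove that the logarithms of any weakly separated family of its minors have a log-concave joint law.
Maximal such families are coordinate systems for the whole matrix.
The result holds at every time and noise strength, and it passes to the directed landscape.
In the weak noise limit, we show that every totally positive matrix is produced by exactly one potential of least $L^2$ norm, and that the Freidlin--Wentzell rate function is strictly convex in each of these coordinate systems.
As an application, we prove Tsai's symmetry breaking conjecture: for the SHE started from two delta functions and conditioned to be large at the midpoint, there are exactly two minimizers.
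\end{abstract}

\maketitle

\section{Introduction and results}

When the noise in the Kardar--Parisi--Zhang (KPZ) equation is small, a rare event is most likely produced by a deterministic potential of least $L^2$ norm.
The \emph{weak noise theory} \cite{KK07,MKV16} studies this minimization, often at the level of the Stochastic Heat Equation (SHE).
It is justified by the Freidlin--Wentzell Large Deviation Principle (LDP) of Lin and Tsai \cite{LT21}.
Krajenbrink and Le Doussal \cite{KLD21} solved the problem with one starting point and one ending point by inverse scattering.
Tsai \cite{Tsa23} proved that, with any finite number of starting and ending points, every minimizer solves an integrable system and can be recovered from its own scattering data.

Integrability leaves open how many minimizers there are.
Once the solution is pushed above its typical value, the variational problem is not convex, and its Euler--Lagrange equations can have several solutions with the same boundary data.
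In \cite{Tsa23}, uniqueness is obtained for one starting and one ending point, under an assumption on the scattering data when the height is large.
For two starting points, uniqueness is expected to fail.
Following the symmetry breaking found by Janas, Kamenev, and Meerson \cite{JKM16} for Brownian initial data, Tsai conjectured that there are then exactly two minimizers \cite[Conjecture~2.10]{Tsa23}.

We show that, for any numbers of starting and ending points, the problem has a convex structure in suitable variables.
The variables are the logarithms of certain minors of the matrix of point-to-point partition functions.
They are the cluster coordinates familiar from total positivity, and each choice of them determines the matrix.

The main result has two parts.
Theorem~\ref{t.lc} says that the law of the matrix is log-concave in these coordinates.
This does not require the noise to be weak, and it also holds for the directed landscape.
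Theorem~\ref{t.wnt} says that the weak noise problem in which the matrix is prescribed has exactly one minimizer, for every totally positive matrix, and that the rate function is strictly convex.
Hence, in the problem of \cite{Tsa23} with delta initial data, two minimizers can coexist only by dividing the mass differently among the starting points.

As an application, Theorem~\ref{t.break} bounds the number of minimizers when the SHE starts from finitely many delta functions and is conditioned to be large at one point.
Every minimizer selects one of the delta functions, and each delta function is selected by at most one minimizer.
This proves the conjecture above.

Let us describe the two main steps.
The first takes place in the log-gamma polymer \cite{Sep12}, with starting points on one side of a square and ending points on an adjacent side.
There the sum of the reciprocal weights, which appears in the exponent of the density, is a sum of ratios of minors.
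Apart from one missing term, it is the superpotential that Marsh and Rietsch \cite{MR20} attach to the Grassmannian.
That function is a positive Laurent polynomial in \emph{every} cluster, a fact central to \cite{RW19}, and so it is convex in the logarithms of every cluster.
We use the freedom in the choice of cluster to include any prescribed weakly separated minors, which may be far apart in the matrix.

The second step is uniqueness.
Log-concavity gives convexity of the rate function, but it gives neither strictness nor information on the potential.
By adding more and more ending points and proving a unique continuation property, we identify the set of minimizers with a compact convex set.
The same set is real analytic, and the two properties together force it to be a point.

We conclude with related works.
Log-concavity is known for the line ensembles generated from \emph{one} starting point.
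See Baslingker, Krishnapur, and Madiman \cite{BKM24} for the Tracy--Widom laws and the Airy$_2$ process, Wu \cite{Wu24} for the Airy and KPZ line ensembles, and Huang and Yang \cite{HY26} for half-space ensembles.
For the log-gamma polymer with one starting point, it can be read off from the geometric RSK identity of O'Connell, Sepp\"al\"ainen, and Zygouras \cite{OSZ14}.
Shift invariance \cite{BGW22} relates certain families of mutually crossing polymers to that case.
We know of no earlier result that covers a matrix with at least two rows and two columns.
In the weak noise theory, limit shapes in the far tails were found in \cite{GLLT23,LT22}, and evidence for symmetry breaking at the level of moments appears in \cite[Appendix~B]{LT23}.
Our results give no closed formula for the rate function and do not locate the height at which the symmetry first breaks.

\subsection*{Outline.}
Section~\ref{s.results} contains the statements and the basic estimates.
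Sections~\ref{s.lc}, \ref{s.wnt}, and \ref{s.break} prove Theorems~\ref{t.lc}, \ref{t.wnt}, and \ref{t.break}, respectively.
Three approximation lemmas are placed in the appendices.

\section{Results and discussions}
\label{s.results}

\subsection{The variational problem}

Fix $T\in(0,\infty)$ and let $\xi$ be the spacetime white noise.
Write $Z_\e(y,x)$ for the value at $(T,x)$ of the mild solution of
\begin{align*}
	\partial_t Z=\tfrac12\partial_{xx}Z+\sqrt{\e}\,\xi Z,\qquad Z(0,\cdot)=\delta_y,
\end{align*}
where the same noise is used for all $y$.
The field $\log Z_\e$ is the KPZ sheet.

Let $\hk(t,x):=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $H:=L^2([0,T]\times\R)$, with norm $\norm{\cdot}$.
Replacing $\sqrt\e\,\xi$ by $w\in H$ gives the kernel
\begin{align}\label{e.FK}
	K_w(s,y;t,x):=\hk(t-s,x-y)\,\E\Big[\exp\int_s^t w(r,B_r)\d r\Big],
\end{align}
where $B$ is a Brownian bridge from $(s,y)$ to $(t,x)$.
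We abbreviate $K_w(y,x):=K_w(0,y;T,x)$.

A \textbf{grid} consists of starting points $Y=\{y_1<\dots<y_n\}$ and ending points $X=\{x_1<\dots<x_m\}$.
A matrix is \textbf{totally positive} if all its minors are strictly positive.
The matrix $M(w):=(K_w(y_i,x_j))_{i,j}$ is totally positive by \eqref{e.KM} below.
Almost surely, so is $(Z_\e(y_i,x_j))_{i,j}$ \cite{LW20}.
For the initial condition $\sum_i e^{\beta_i}\delta_{y_i}$, the variational problem of \cite{Tsa23} is
\begin{align}\label{e.tsai}
	\min\Big\{\tfrac12\norm{w}^2:\ \sum_{i=1}^n e^{\beta_i}K_w(y_i,x_j)=e^{\alpha_j},\ j=1,\dots,m\Big\}.
\end{align}
A minimizer exists by \cite[Theorem~2.1]{Tsa23}.

\subsection{Weakly separated minors}

A \textbf{minor} is indexed by a pair $(I,J)$ of nonempty finite subsets of $\R$ of equal size.
For a kernel $K$, set $\Delta_{I,J}(K):=\det(K(y,x))_{y\in I,x\in J}$, with both sets in increasing order.
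Draw $I$ on the bottom line $\{t=0\}$ and $J$ on the top line $\{t=T\}$.
Order the boundary of the strip cyclically: the bottom line from left to right, and then the top line from right to left.
The following notion is due to Leclerc and Zelevinsky \cite{LZ98}.

\begin{defn}
Given two minors $(I,J)$ and $(I',J')$, consider the boundary sets
\begin{align*}
	A:=(I'\setminus I)\sqcup(J\setminus J'),\qquad B:=(I\setminus I')\sqcup(J'\setminus J).
\end{align*}
The minors are \textbf{weakly separated} if no four points in cyclic order belong alternately to $A$ and $B$.
A family is weakly separated if every two of its members are.
A \textbf{cluster} of a grid is a maximal weakly separated family of minors with $I\subset Y$ and $J\subset X$.
\end{defn}

Two entries $(y,x)$ and $(y',x')$ are weakly separated exactly when $(y-y')(x-x')\le0$.
In particular, the entries of one row are weakly separated.
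A $2\times2$ matrix has two clusters, $\{M_{11},M_{12},M_{21},\det M\}$ and $\{M_{22},M_{12},M_{21},\det M\}$.
For every grid, the minors with consecutive rows and columns that meet the last row or the last column form a cluster, which we call $\cC_*$.
Every cluster has $nm$ members, and their logarithms identify the totally positive matrices with $\R^{nm}$; see Proposition~\ref{p.cluster}.
We call this identification a \textbf{cluster chart}.

Weak separation does not refer to a grid.
Hence a cluster of one grid extends to a cluster of any larger grid.
We will use this observation repeatedly.

\subsection{Main result}

Let $\cL(I,0;J,1)$ denote the extended directed landscape of Dauvergne and Zhang \cite{DaZ21}.
It is the largest total length of $|I|$ disjoint paths from $I$ at time $0$ to $J$ at time $1$ in the directed landscape of \cite{DOV22}.

\begin{thm}\label{t.lc}
Let $\cA$ be a finite weakly separated family of minors.
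\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item For all $T,\e>0$, the vector $(\log\Delta_{I,J}(Z_\e))_{(I,J)\in\cA}$ has a log-concave law.
In particular, the restriction of the KPZ sheet to any grid has a log-concave law in every cluster chart.
\item The vector $(\cL(I,0;J,1))_{(I,J)\in\cA}$ has a log-concave law.
\end{enumerate}
\end{thm}

\begin{rmk}
The hypothesis cannot be dropped.
Write $\cL_{ij}:=\cL(y_i,0;x_j,1)$ on a $2\times2$ grid.
The variable $\cL_{11}+\cL_{22}-\cL_{12}-\cL_{21}$ has positive mean.
When $x_2-x_1$ is small it also has an atom at $0$, because $\cL(y_2,0;\cdot,1)-\cL(y_1,0;\cdot,1)$ is locally constant almost everywhere \cite{BGH21}.
The four entries are therefore not jointly log-concave.
They become so when $\cL_{22}$ is replaced by the two-path value.
\end{rmk}

For the second part of the main result, set $F_\cA(w):=(\log\Delta_{I,J}(K_w))_{(I,J)\in\cA}$ and
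\begin{align}\label{e.rate}
	R_\cA(a):=\inf\big\{\tfrac12\norm{w}^2:\ F_\cA(w)=a\big\},\qquad a\in\R^\cA.
\end{align}

\begin{thm}\label{t.wnt}
Let $\cA$ be a finite weakly separated family of minors.
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item For every $a\in\R^\cA$, the problem \eqref{e.rate} has exactly one minimizer, and it depends continuously on $a$.
In particular, for every grid and every totally positive matrix $M$, there is a unique $w\in H$ of least norm with $M(w)=M$.
\item The rate function $R_\cA$ is finite, strictly convex, and continuously differentiable on $\R^\cA$.
\end{enumerate}
\end{thm}

No sign condition is imposed: some coordinates may lie in the upper tail and others in the lower tail.
The constraints in \eqref{e.tsai} involve $w$ only through $M(w)$, so the next statement follows at once.

\begin{cor}\label{c.reduce}
Let $\cC$ be a cluster of the grid.
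The map $F_\cC$ is a bijection from the minimizers of \eqref{e.tsai} to the minimizers of the strictly convex function $R_\cC$ on the subset of $\R^{nm}$ where $\sum_i e^{\beta_i}M_{ij}=e^{\alpha_j}$ for all $j$.
When $n=1$, the problem \eqref{e.tsai} has a unique minimizer for all $m$ and all $\alpha_1,\dots,\alpha_m$.
\end{cor}

\subsection{Application to symmetry breaking}

Consider \eqref{e.tsai} with $m=1$, $x_1=0$, and $\alpha_1=\alpha$.
Let $b_i:=e^{\beta_i}\hk(T,y_i)$ be the contribution of the $i$-th delta function when $w=0$.

\begin{thm}\label{t.break}
There exist $\alpha_{\mathrm c}<\infty$ and $c>0$, depending on $T$ and the initial condition, such that the following holds for all $\alpha>\alpha_{\mathrm c}$.
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item Every minimizer $w$ selects an index $i$, in the sense that
\begin{align*}
	\sum_{j\neq i}e^{\beta_j}K_w(y_j,0)\le e^{-c\sqrt\alpha}\,e^{\alpha}.
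\end{align*}
The selected index satisfies $b_i=\max_j b_j$, and distinct minimizers select distinct indices.
\item For the initial condition $\delta_{-\zeta}+\delta_\zeta$ with $\zeta>0$, there are exactly two minimizers.
They are exchanged by $x\mapsto-x$.
\end{enumerate}
\end{thm}

Part (b) is \cite[Conjecture~2.10]{Tsa23}.

\subsection{Notation and basic estimates}
\label{s.basic}

The constants $c,C\in(0,\infty)$ may change from line to line and may depend on $T$ and the grid.
We write $\norm{\cdot}_p$ for the $L^p(\R)$ norm in the space variable.

A locally finite measure $\nu$ on $\R^d$ is log-concave if $\nu(sA+(1-s)B)\ge\nu(A)^s\nu(B)^{1-s}$ for all compact $A,B$ and $s\in(0,1)$.
A density $e^{-V}$ with $V$ convex gives such a measure.
The property is preserved by affine images and by vague limits \cite{Pre73,Bor74}.

Expanding \eqref{e.FK} gives
\begin{align}\label{e.series}
	K_w(s,y;t,x)=\sum_{\ell\ge0}\langle f_\ell,w^{\otimes\ell}\rangle,
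	\qquad
	\norm{f_\ell}^2=\frac{\sqrt\pi\,(t-s)^{\ell/2}}{2^\ell\,\Gamma(\frac{\ell+1}{2})}\,\hk(t-s,x-y)^2.
\end{align}
Here $f_\ell$ is the product of the $\ell+1$ heat kernels along a time-ordered chain of $\ell$ points from $(s,y)$ to $(t,x)$; compare \cite[Appendix~B]{Tsa23}.
Because of the time ordering, the $\ell$-th term is at most $\norm{f_\ell}\norm{w}^\ell/\sqrt{\ell!}$.
Hence $K_w$ is continuous in its endpoints, and it is real analytic and weakly sequentially continuous in $w$.
Summing the series for the upper bound and using Jensen's inequality in \eqref{e.FK} for the lower bound, we get
\begin{align}\label{e.gauss}
	e^{-C\norm{w}}\le\frac{K_w(s,y;t,x)}{\hk(t-s,x-y)}\le Ce^{C\norm{w}^{4/3}}.
\end{align}

Given a grid, set $q_i(t,x):=K_w(0,y_i;t,x)$ and $p_j(t,x):=K_w(t,x;T,x_j)$.
The gradient of $M_{ij}(w)$ in $H$ is
\begin{align}\label{e.grad}
	\nabla M_{ij}(w)=q_ip_j.
\end{align}
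By \eqref{e.gauss}, the kernel of its Hessian is bounded by a multiple of the symmetrization of $f_2$.
The Hessian is therefore a compact operator.

The Karlin--McGregor path-switching argument gives
\begin{align}\label{e.KM}
	\Delta_{I,J}(K_w)=\Delta_{I,J}(K_0)\,\E\Big[\exp\sum_i\int_0^T w(t,B^i_t)\d t\Big].
\end{align}
The $B^i$ are independent bridges from $I$ to $J$, conditioned on the positive-probability event that they do not meet.
Jensen's inequality in \eqref{e.KM} and the upper bound in \eqref{e.gauss} yield
\begin{align}\label{e.growth}
	|\log\Delta_{I,J}(K_w)|\le C(1+\norm{w}^{4/3}).
\end{align}

\section{The polymer in cluster charts: Proof of Theorem~\ref{t.lc}}
\label{s.lc}

\subsection{Facts about clusters}

Label the rows of an $n\times m$ matrix by $1,\dots,n$ and the $j$-th column by $n+m+1-j$.
The minors of the matrix are the Pl\"ucker coordinates of a point of the Grassmannian $\mathrm{Gr}(n,n+m)$.
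The minor $(I,J)$ corresponds to the labels of the rows outside $I$ and of the columns in $J$, and the coordinate of $\{1,\dots,n\}$ equals $1$.
Under this correspondence, our definition of weak separation is the one in \cite{OPS15}.
We use the following known results.

\begin{prop}\label{p.cluster}
Fix an $n\times m$ grid.
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item Every cluster has $nm$ members.
It contains the minors formed by the first $r$ rows and last $r$ columns, and those formed by the last $r$ rows and first $r$ columns.
Any two clusters are linked by a sequence of mutations.
A mutation replaces one minor $\Delta$ by a minor $\Delta'$ such that $\Delta\Delta'$ is a sum of two monomials in the other members.
\item Every minor is a Laurent polynomial with nonnegative coefficients in the members of any given cluster.
\item Every cluster chart is an analytic diffeomorphism from the totally positive matrices onto $\R^{nm}$.
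The changes between cluster charts preserve Lebesgue measure.
\end{enumerate}
\end{prop}

Part (a) is \cite[Theorems~1.3 and 1.4]{OPS15}, together with the three-term Pl\"ucker relation.
The corner minors named there correspond to cyclic intervals, which are weakly separated from everything.
For (b), the Pl\"ucker coordinates are cluster variables or frozen variables of a skew-symmetric cluster algebra \cite{Sco06}.
Maximal weakly separated families are clusters of that algebra \cite[Theorem~1.6]{OPS15}, so the positivity theorem of Lee and Schiffler \cite{LS15} applies.
For $\cC_*$, the first claim in (c) is the classical parametrization by initial minors \cite{FZ00}, with rows and columns reversed.
The rest of (c) follows from (a), since a mutation changes a single coordinate $z$ to $-z$ plus an analytic function of the other coordinates.

\subsection{The log-gamma matrix}

Take numbers $u_{ij}>0$ for $(i,j)\in\{1,\dots,N\}^2$, with $i$ the horizontal coordinate.
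The weight of an up-right lattice path is the product of $1/u_{ij}$ over its vertices.
Let $M_{ab}$ be the total weight of the paths from the source $(a,1)$ to the sink $(N,N+1-b)$.
By the Lindstr\"om--Gessel--Viennot lemma, $\Delta_{I,J}=\Delta_{I,J}(M)$ is the total weight of the systems of disjoint paths from the sources in $I$ to the sinks in $J$.

Put $[r]:=\{1,\dots,r\}$, $[r]^+:=[r-1]\cup\{r+1\}$, and $\langle r\rangle:=\{N-r+1,\dots,N\}$.

\begin{lem}\label{l.W}
The logarithms of the minors in $\cC_*$ are an invertible linear function of $(\log u_{ij})$.
Further, $\det M=\prod u_{ij}^{-1}$ and
\begin{align}\label{e.W}
	\sum_{i,j}u_{ij}
	=W(M):=\frac{\Delta_{[N-1],[N-1]}}{\Delta_{[N],[N]}}
	+\sum_{r=1}^{N-1}\Big(\frac{\Delta_{[r]^+,\langle r\rangle}}{\Delta_{[r],\langle r\rangle}}
	+\frac{\Delta_{\langle r\rangle,[r]^+}}{\Delta_{\langle r\rangle,[r]}}\Big).
\end{align}
\end{lem}

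\begin{proof}
Each minor in $\cC_*$ has exactly one path system, which fills a rectangle $[a,N]\times[1,h]$.
Each of the $N^2$ such rectangles occurs once.
This proves the first claim and the formula for $\det M$.

A path visits one vertex on each antidiagonal $\{i+j=d\}$ between its ends, and a disjoint system is determined by the set it occupies.
Paths to the sinks $\langle r\rangle$ stay in the box $[1,N]\times[1,r]$, and the system from the sources $[r]$ fills this box.
Now take the sources $[r]^+$.
Counting the paths on each antidiagonal shows that a system fills the box except for one vertex on $\{i+j=r+1\}$.
Any of these $r$ vertices can be the omitted one.
Indeed, if it is $(i,r+1-i)$, the first $r-1$ paths have horizontal coordinates $[r-1]$, $[r]\setminus\{i\}$, and $\{2,\dots,r\}$ on the antidiagonals $d=r,r+1,r+2$, and these sets are joined by up-right steps.
Hence
\begin{align*}
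	\Delta_{[r]^+,\langle r\rangle}/\Delta_{[r],\langle r\rangle}=\sum_{i+j=r+1}u_{ij}.
\end{align*}
The same count shows that the first ratio in \eqref{e.W} is the sum of the $u_{ij}$ over $\{i+j=N+1\}$.
The reflection $(i,j)\mapsto(N+1-j,N+1-i)$ transposes $M$, so the remaining ratios give the antidiagonals with $d>N+1$.
\end{proof}

\begin{prop}\label{p.discrete}
Let the $u_{ij}$ be independent $\mathrm{Gamma}(\theta)$ variables, where $\theta>0$.
The logarithms of any weakly separated family of minors of $M$ have a log-concave joint law.
\end{prop}

\begin{proof}
Extend the family to a cluster $\cC$.
The vector $(\log u_{ij})$ has density proportional to $\prod u_{ij}^\theta e^{-u_{ij}}$.
By Lemma~\ref{l.W} and Proposition~\ref{p.cluster}(c), the passage from this vector to the chart of $\cC$ has constant Jacobian.
In that chart, $M$ therefore has density proportional to
\begin{align*}
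	\exp\big(-\theta\log\det M-W(M)\big).
\end{align*}
All denominators in \eqref{e.W}, including $\det M$, belong to $\cC$ by Proposition~\ref{p.cluster}(a).
Thus $\log\det M$ is a coordinate.
By Proposition~\ref{p.cluster}(b), $W$ is a nonnegative combination of exponentials of linear functions of the coordinates, so it is convex.
The law is log-concave, and so are its marginals.
\end{proof}

\subsection{The limit to the SHE}

Choose
\begin{align}\label{e.scaling}
	\delta:=\sqrt{\frac{T}{2N}},\qquad
	\theta:=2+\frac{2}{\e\delta},\qquad
	\kappa:=\frac{\theta-1}{2},\qquad
	\widehat Z_{ab}:=\frac{\theta-1}{2\delta}\,\kappa^{2N-a-b}M_{ab}.
\end{align}
By Lemma~\ref{l.conv}, there is a coupling in which $\widehat Z_{ab}\to Z_\e(y,x)$ in $L^2$ whenever $N\to\infty$, $\delta a\to y\ge0$, and $\delta b\to x\ge0$.

By translation invariance, we may assume that all points occurring in $\cA$ are positive.
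Replace each point $z$ by the index $\lceil z/\delta\rceil$.
For large $N$ this preserves the order of the points, hence weak separation.
The normalization in \eqref{e.scaling} rescales rows and columns, so it shifts each log-minor by a constant.
The limiting minors are almost surely positive.
Theorem~\ref{t.lc}(a) now follows from Proposition~\ref{p.discrete}.

\subsection{The limit to the directed landscape}

We take three limits, each of which preserves log-concavity.
First let $\theta\to0$.
The variables $\theta\log(1/u_{ij})$ converge in law to standard exponentials, and $\theta\log\Delta_{I,J}$ converges to the corresponding disjoint-path last passage value.

Next, use only sinks of bounded height, center the weights, and let the width of the square tend to infinity.
By Donsker's theorem, the conclusion of Proposition~\ref{p.discrete} holds for disjoint-path values in Brownian last passage percolation.
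Here the sources lie on the lowest line, and the sinks lie at a common position on different lines.

For the last limit, write points as (position, line), with the lines numbered upward from $0$.
By \cite[Theorems~1.5 and 1.6]{DaZ21}, the disjoint-path values from the points $(2y\,L^{2/3},0)$, $y\in I$, to the points $(tL+2x\,L^{2/3},\lfloor tL\rfloor)$, $x\in J$, converge in law as $L\to\infty$ to the continuous field $\cL(I,0;J,t)$.
The convergence is locally uniform.
The values are divided by $L^{1/3}$ after subtracting $2tL|I|+2L^{2/3}(\sum_J x-\sum_I y)$.

Our sinks do not lie on a common line, so we compare them with sinks that do.
By translation invariance, assume that the ending points $x_1<\dots<x_m$ are positive.
Set $d_j:=\lfloor2x_jL^{2/3}\rfloor$ and $D:=2d_m$, and consider
\begin{align*}
	P_j^-:=(L-D+d_j,\,L-D),\qquad P_j:=(L,\,L-d_j),\qquad P_j^+:=(L+d_j,\,L).
\end{align*}
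The $P_j$ are admissible sinks.
For each $j$ the three points lie on one diagonal, and different diagonals are at distance of order $L^{2/3}$.

A geodesic across $h$ lines along a diagonal has value $2h+O(h^{1/3})$ and stays within $O(h^{2/3})$ of the diagonal, in probability \cite{DOV22}.
Here $h=O(L^{2/3})$.
With probability tending to one, the geodesics from $P_j$ to $P_j^+$ are therefore disjoint, and so are those from $P_j^-+(0,1)$ to $P_j$.
The former can be appended to any disjoint system that ends at points $P_j$, since such a system uses only positions up to $L$.
The latter can be appended to any system that ends at points $P_j^-$, since such a system uses only lines up to $L-D$.
Let $V^-,V,V^+$ be the values for $(I,J)$ with the three choices of sinks.
We obtain, in probability,
\begin{align*}
	V^-+2\sum_{x_j\in J}(D-d_j)-o(L^{1/3})\le V\le V^+-2\sum_{x_j\in J}d_j+o(L^{1/3}).
\end{align*}
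After the same centering, the two outer expressions converge jointly to the same limit $\cL(I,0;J,1)$.
This holds jointly over $(I,J)\in\cA$ and proves Theorem~\ref{t.lc}(b).

\section{The uniqueness of the minimizer: Proof of Theorem~\ref{t.wnt}}
\label{s.wnt}

Fix a grid $(Y,X)$ and a cluster $\cC\supset\cA$ of it.
By weak compactness and weak continuity, the infimum in \eqref{e.rate} is attained whenever it is finite.

\subsection{Convexity and finiteness}
\label{s.convex}

Let $\nu_\e$ be the law of the matrix $(Z_\e(y_i,x_j))$ in the chart of $\cC$.
By Lemma~\ref{l.ldp}, for closed balls $B_r(a)$,
\begin{align}\label{e.local}
	\lim_{r\to0}\liminf_{\e\to0}\e\log\nu_\e(B_r(a))
	=\lim_{r\to0}\limsup_{\e\to0}\e\log\nu_\e(B_r(a))=-R_\cC(a).
\end{align}
Applying Theorem~\ref{t.lc}(a) to pairs of balls shows that $R_\cC$ is convex.
The set $\{R_\cC<\infty\}$ is then convex.
It is dense by Lemma~\ref{l.dense}, so it is all of $\R^{nm}$.
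Minimizing over the coordinates in $\cC\setminus\cA$ shows that $R_\cA$ is also finite and convex.

\subsection{The tilted problem}

For $\lambda\in\R^\cA$, set
\begin{align*}
	G(w):=\tfrac12\norm{w}^2-\lambda\cdot F_\cA(w),
\end{align*}
and let $\cM$ be the set of minimizers of $G$.
The core of the proof is the following.

\begin{prop}\label{p.tilt}
For every $\lambda\in\R^\cA$, the set $\cM$ consists of one point.
\end{prop}

By \eqref{e.growth}, the set $\cM$ is nonempty and weakly compact.
On $\cM$ we have $\frac12\norm{w}^2=\min G+\lambda\cdot F_\cA(w)$, so weak convergence implies convergence of the norms.
Hence $\cM$ is compact in $H$.
By \eqref{e.grad}, every $w\in\cM$ satisfies
\begin{align}\label{e.EL}
	w=\sum_{i,j}c_{ij}\,q_ip_j,
	\qquad
	c_{ij}:=\frac{\partial}{\partial M_{ij}}\sum_{(I,J)\in\cA}\lambda_{I,J}\log\Delta_{I,J}(M)\Big|_{M=M(w)}.
\end{align}
The coefficients $c_{ij}$ depend on $w$ only through $M(w)$.

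\subsection{Unique continuation}

We show that a minimizer is determined by its $n$ terminal profiles, and that the same is true to first order.
The argument is a backward uniqueness estimate with exponential weights, in the spirit of \cite{AN67}.

\begin{lem}\label{l.uc}
Let $w\in\cM$.
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item If $\til w\in\cM$ and $K_{\til w}(y_i,\cdot)=K_w(y_i,\cdot)$ for all $i$, then $\til w=w$.
\item If $\eta$ lies in the kernel of the Hessian of $G$ at $w$, and the derivative of $K_w(y_i,x)$ in the direction $\eta$ vanishes for all $i$ and $x$, then $\eta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), let $\til q_i,\til p_j$ be the functions associated with $\til w$, and set $\eta:=\til w-w$, $u_i:=\til q_i-q_i$, and $v_j:=\til p_j-p_j$.
In (b), set $\til q_i:=q_i$ and $\til p_j:=p_j$, and let $u_i,v_j$ be the derivatives of $q_i,p_j$ in the direction $\eta$.
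In both cases, Duhamel's formula gives
\begin{align}
	u_i(t,x)&=\int_0^t\!\!\int_\R(\eta\til q_i)(s,z)\,K_w(s,z;t,x)\d z\d s,\label{e.u}\\
	v_j(t,x)&=\int_t^T\!\!\int_\R K_w(t,x;s,z)\,(\eta\til p_j)(s,z)\d z\d s.\label{e.v}
\end{align}
The hypothesis is $u_i(T,\cdot)=0$.
It implies that $M$, and hence $c_{ij}$, does not vary.
Taking the difference or the derivative of \eqref{e.EL}, we get
\begin{align}\label{e.eta}
	\eta=\sum_{i,j}c_{ij}(u_ip_j+\til q_iv_j).
\end{align}

In this proof the constants may depend on $w$ and $\eta$, and the norms of $u$ and $v$ are summed over the indices.
By \eqref{e.gauss} and the Cauchy--Schwarz inequality, $|u_i|\le C\hk(t,x-y_i)$ and $|v_j|\le C\hk(T-t,x_j-x)$.
For $t$ bounded away from $0$, it follows that
\begin{align}\label{e.apriori}
\begin{gathered}
	\norm{\til q_i(t)}_\infty\le C,\qquad
	\norm{w(t)}_\infty+\norm{p_j(t)}_\infty\le C(T-t)^{-1/2},\\
	\norm{\eta(t)}_2+\norm{\til p_j(t)}_2\le C(T-t)^{-1/4}.
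\end{gathered}
\end{align}
By \eqref{e.u}, the function $u_i$ is a mild solution of $\partial_tu_i=\frac12\partial_{xx}u_i+\phi_i$ with $\phi_i:=wu_i+\eta\til q_i$.
In particular, it is continuous from $(0,T]$ to $L^2(\R)$.

Let $t_1\le T$ be the smallest time such that $u$ and $\eta$ vanish on $(t_1,T)$, and suppose that $t_1>0$.
Then $u(t_1)=0$.
For $t_0\in(t_1/2,t_1)$ and $\tau>0$, define the finite quantities
\begin{align*}
	A:=\sup_{t\in[t_0,t_1]}e^{\tau t}\norm{u(t)}_2,
	\qquad
	B:=\sup_{t\in[t_0,t_1)}e^{\tau t}(T-t)^{1/2}\norm{\eta(t)}_2.
\end{align*}
Below, $o(1)$ tends to zero as $t_0\uparrow t_1$, uniformly in $\tau$.

The kernel $K_w(t,\cdot;s,\cdot)$ maps $L^1$ to $L^2$ with norm at most $C(s-t)^{-1/4}$.
Using this and \eqref{e.apriori} in \eqref{e.v}, we find for $t\in[t_0,t_1)$ that
\begin{align*}
	e^{\tau t}(T-t)^{1/2}\norm{v(t)}_2
	\le CB\,(T-t)^{1/2}\int_t^{t_1}(s-t)^{-1/4}(T-s)^{-3/4}\d s=o(1)B.
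\end{align*}
To see the last equality, note that the integral is small when $t_1<T$.
When $t_1=T$, the integral is a constant and the factor in front of it is small.
Inserting this bound in \eqref{e.eta} gives $B\le CA+o(1)B$.
For $t_0$ close to $t_1$ we thus have
\begin{align}\label{e.BA}
	B\le CA,\qquad e^{\tau t}\norm{\phi_i(t)}_2\le C(T-t)^{-1/2}A.
\end{align}

Take the Fourier transform in $x$.
The function $e^{\tau t}\hat u_i(t,\omega)$ solves a linear ODE with growth rate $\tau-\omega^2/2$ and forcing $e^{\tau t}\hat\phi_i$.
Where the rate is nonpositive, integrate forward from $t_0$.
Where it is positive, integrate backward from $t_1$.
In both cases the propagator is at most $1$, so
\begin{align*}
	A\le e^{\tau t_0}\norm{u(t_0)}_2+\sum_i\int_{t_0}^{t_1}e^{\tau s}\norm{\phi_i(s)}_2\d s
	\le e^{\tau t_0}\norm{u(t_0)}_2+o(1)A.
\end{align*}
Fix $t_0$ close to $t_1$.
Then $\norm{u(t)}_2\le2e^{-\tau(t-t_0)}\norm{u(t_0)}_2$ on $[t_0,t_1]$ for every $\tau$.
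Sending $\tau\to\infty$ gives $u=0$ on this interval, and \eqref{e.BA} gives $\eta=0$ there.
This contradicts the choice of $t_1$.
Hence $t_1=0$ and $\eta=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.tilt}}

Choose finite sets $X=X_0\subset X_1\subset\cdots$ whose union is dense in $\R$.
Choose clusters $\cC=\cC_0\subset\cC_1\subset\cdots$ of the grids $(Y,X_k)$, and write $F_k:=F_{\cC_k}$.
The set $F_k(\cM)$ is the set of minimizers of $a\mapsto R_{\cC_k}(a)-\lambda\cdot a|_\cA$.
By Section~\ref{s.convex},
\begin{align}\label{e.image}
	F_k(\cM)\text{ is convex for every }k.
\end{align}
Since $F_k(w)$ determines $K_w$ on $Y\times X_k$, Lemma~\ref{l.uc}(a) shows that the maps $F_k$ together separate the points of $\cM$.

Suppose that $\cM$ has more than one point.
Then some coordinate $\psi$ of some $F_k$ is not constant on $\cM$.
Let $w_0$ maximize $\psi$ on $\cM$, and take $w_1\in\cM$ with $\psi(w_1)<\psi(w_0)$.
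We will extend the segment from $F_k(w_1)$ to $F_k(w_0)$ beyond its end.

The Hessian of $G$ at $w_0$ is the identity plus a compact self-adjoint operator.
Its kernel $E$ is therefore finite-dimensional, and it is invertible on $E^\perp$.
By the analytic implicit function theorem, there is an open neighborhood $U$ of $w_0$ such that
\begin{align*}
	\Sigma:=\{w\in U:\nabla G(w)\in E\}
\end{align*}
is a real analytic manifold with tangent space $E$ at $w_0$.
It contains $\cM\cap U$.

By Lemma~\ref{l.uc}(b), the kernels of $DF_k(w_0)|_E$ decrease to $\{0\}$, so one of them equals $\{0\}$.
Shrink $U$ so that the corresponding $F_k$ is an analytic embedding of $\Sigma$.
The same then holds for all larger $k$.
The compact sets $\{w\in\cM\setminus U:F_k(w)=F_k(w_0)\}$ decrease to the empty set, so they are eventually empty.
We can thus fix $k$ with three properties:
\begin{itemize}[leftmargin=20pt]
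\item $\psi$ is a coordinate of $F_k$;
\item $F_k|_\Sigma$ has an analytic left inverse $\pi$, defined near $F_k(w_0)$;
\item $w_0$ is the only preimage of $F_k(w_0)$ in $\cM$.
\end{itemize}

Put $a(s):=(1-s)F_k(w_0)+sF_k(w_1)$.
By \eqref{e.image}, for $s\in[0,1]$ there is $w_s\in\cM$ with $F_k(w_s)=a(s)$.
By compactness and the third property, $w_s\to w_0$ as $s\downarrow0$.
Hence $w_s\in\Sigma$ and $w_s=\pi(a(s))$ for small $s\ge0$.
The functions
\begin{align*}
	s\mapsto F_k\big(\pi(a(s))\big)-a(s),\qquad s\mapsto G\big(\pi(a(s))\big)-\min G
\end{align*}
are analytic near $0$ and vanish for small $s\ge0$.
They therefore vanish for small $s<0$ as well.
For such $s$, the point $\pi(a(s))$ lies in $\cM$, and the value of $\psi$ there is $(1-s)\psi(w_0)+s\psi(w_1)>\psi(w_0)$.
This contradiction proves Proposition~\ref{p.tilt}.

\subsection{Completing the proof}

The finite convex function $R_\cA$ has a subgradient $\lambda$ at each point $a$.
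Every minimizer of \eqref{e.rate} minimizes $G$ for this $\lambda$, so it is unique by Proposition~\ref{p.tilt}.
If $R_\cA$ were affine on a segment, a subgradient at the midpoint would also be a subgradient at both ends, and $G$ would have two minimizers.
Hence $R_\cA$ is strictly convex.
If $a_k\to a$, the norms of the minimizers converge because $R_\cA$ is continuous.
Every weak limit point is then the minimizer for $a$, which gives convergence in $H$.

It remains to show that the subgradient is unique.
The minimizer satisfies $w=\sum\lambda_{I,J}\nabla\log\Delta_{I,J}(K_w)$.
By Proposition~\ref{p.cluster}(c) and \eqref{e.grad}, it suffices to show that the $nm$ functions $q_ip_j$ are linearly independent.
Suppose that $\sum d_{ij}q_ip_j=0$, and let $x$ be closer to $y_i$ than to the other starting points.
By \eqref{e.gauss}, $q_{i'}(t,x)/q_i(t,x)\to0$ as $t\to0$ for $i'\neq i$.
Thus $\sum_jd_{ij}K_w(x,x_j)=0$ for all $x$ in an interval.
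Total positivity forces $d_{ij}=0$ for all $j$.
This completes the proof of Theorem~\ref{t.wnt}.

\section{Symmetry breaking: Proof of Theorem~\ref{t.break}}
\label{s.break}

Reversing time exchanges the starting and ending points and preserves $\norm{w}$.
We may therefore work with one starting point $0$ and the ending points $x_j:=y_j$, $j=1,\dots,n$.
Set
\begin{align*}
	g_j(w):=\log\frac{K_w(0,x_j)}{\hk(T,x_j)},
	\qquad
	\Phi(g):=\log\sum_{j=1}^nb_je^{g_j},
	\qquad
	Q(g):=\sum_{j=1}^{n-1}\frac{(g_{j+1}-g_j)^2}{x_{j+1}-x_j}.
\end{align*}
Let $R(g)$ be the rate function \eqref{e.rate} of these $n$ entries, written in the coordinates $g$, so that $R(0)=0$.
By Corollary~\ref{c.reduce}, we need to count the minimizers of $R$ on $\{\Phi=\alpha\}$.

The shear $w(t,x)\mapsto w(t,x-vt)$ preserves $\norm{w}$.
By \eqref{e.FK}, it translates the function $K_w(0,\cdot)/\hk(T,\cdot)$ by $vT$.
Hence $R$ is unchanged when all the $x_j$ are translated together.
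In particular, the one-point rate function, which we call $\varphi$, does not depend on the point.

\subsection{Strong convexity}

The next lemma is the weak noise form of Wu's observation \cite{Wu24} that the KPZ line ensemble is a log-concave perturbation of Brownian motions.
We give a proof from the lattice model.

\begin{lem}\label{l.strong}
The function $R-\frac12Q$ is convex.
\end{lem}

\begin{proof}
By the shear, assume that $x_1>0$.
Use the scaling \eqref{e.scaling}, and set $U_b:=\log\widehat Z_{1b}$ and $D_b:=U_{b+1}-U_b$.
By \cite[Theorems~3.1 and 3.2]{OSZ14}, geometric RSK produces an array $(t_{ij})$ with $t_{N,h}=M_{1,N+1-h}$ such that $(\log t_{ij})$ has density proportional to
\begin{align*}
	\exp\Big(-\theta\sum_i\log t_{ii}-\frac1{t_{11}}-\sum_{i,j}\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}}\Big),
	\qquad t_{0j}=t_{i0}:=0.
\end{align*}
The terms $t_{N,h-1}/t_{N,h}$ are the quantities $\kappa e^{D_b}$.
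Keep these terms and integrate out the other variables.
This shows that $(U_b)$ has a density
\begin{align}\label{e.top}
	\exp\Big(-\kappa\sum_be^{D_b}-V(U)\Big),\qquad V\text{ convex}.
\end{align}

Fix $r>0$, set $n_j:=\lceil x_j/\delta\rceil$, and consider the event $\Omega_N:=\{D_b\ge-2r\text{ for all }b\le n_n\}$.
We claim that $\P(\Omega_N)\to1$.
Applying Lemma~\ref{l.conv} along subsequences gives $\max_{b\le n_n}\P(|D_b|>r/3)\to0$.
By \eqref{e.top}, $D_b$ has a density $\rho_b(z)=\exp(-\kappa e^z-V_b(z))$ with $V_b$ convex.
For large $N$ its mode is at least $-r$, since otherwise $[-r,-r/3]$ would carry as much mass as $[-r/3,r/3]$.
On $[-2r,-r]$ the function $-\log\rho_b$ is thus nonincreasing, with second derivative at least $\kappa e^{-2r}$.
Together with convexity, this gives $\rho_b(z)\le\exp(-\kappa e^{-2r}r^2/2)\,\rho_b(z+r)$ for all $z\le-2r$.
Hence $\P(D_b<-2r)\le\exp(-\kappa e^{-2r}r^2/2)$.
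Since $\kappa\delta\to1/\e$, a union bound proves the claim.

The event $\Omega_N$ is a convex set of values of $U$.
On it, the Cauchy--Schwarz inequality shows that
\begin{align*}
	\kappa\sum_be^{D_b}-\frac{\kappa e^{-2r}}2\sum_{j=1}^{n-1}\frac{(U_{n_{j+1}}-U_{n_j})^2}{n_{j+1}-n_j}
\end{align*}
is convex.
Let $\nu_\e$ be the law of $(\log Z_\e(0,x_j))_j$.
Project \eqref{e.top}, restricted to $\Omega_N$, onto $(U_{n_j})_j$, and let $N\to\infty$ and then $r\to0$.
We find that the measure $e^{Q/2\e}\nu_\e$ is log-concave.
The lemma follows from \eqref{e.local}, since translating the coordinates changes $Q$ only by an affine function.
\end{proof}

\subsection{The peak of the one-point minimizer}

\begin{lem}\label{l.peak}
Let $w$ be the minimizer for the single constraint $g_i(w)=a$, and let $d:=|x_i-x_j|$.
Then
\begin{align*}
	g_i(w)-g_j(w)\ge\frac{d\,\varphi'(a)}2-\frac{d^2}{2T}.
\end{align*}
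\end{lem}

\begin{proof}
By the shear, assume that $x_i=0$.
By uniqueness, $w$ is then even in $x$.
Let $R_3(h_-,h_0,h_+)$ be the rate function of $\log Z_\e(0,\cdot)$ at the points $-d,0,d$.

We use the Gibbs property of the KPZ line ensemble \cite[Theorem~2.15]{CH16}, rescaled to noise strength $\e$.
Condition on the lower curves and on $\log Z_\e(0,\cdot)$ outside $(-d,d)$.
On $[-d,d]$, this curve is then a Brownian bridge with diffusivity $\e$, reweighted by a nondecreasing function of the path.
The bridge is the sum of a tent function determined by its midpoint and an independent remainder.
Given $h_\pm$, the conditional density of $h_0$ is therefore
\begin{align*}
	\exp\Big(-\frac{(h_0-h_-)^2+(h_+-h_0)^2}{2\e d}\Big)
\end{align*}
times a nondecreasing function of $h_0$.
By \eqref{e.local}, this gives $\partial_{h_0}R_3\le(2h_0-h_--h_+)/d$ everywhere.
At the point produced by $w$, the left side equals $\varphi'(a)$ and the right side equals $2(g_i-g_j)/d+d/T$.
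\end{proof}

\subsection{Counting the minimizers}

Throughout, $\alpha$ is large and the constants do not depend on it.
Set $a_i:=\alpha-\log b_i$ and $\mu_i:=\varphi'(a_i)$.
By \eqref{e.gauss}, $\varphi(a)\ge ca^{3/2}$ for large $a$.
Since $\varphi$ is convex and $\varphi(0)=0$,
\begin{align}\label{e.mu}
	\mu_i\ge\varphi(a_i)/a_i\ge c\sqrt\alpha.
\end{align}
Let $g^i$ minimize $R$ on $\{g_i=a_i\}$.
Then $R(g^i)=\varphi(a_i)$, and $\nabla R(g^i)$ is $\mu_i$ times the $i$-th unit vector.

\smallskip
\noindent\emph{Step 1: selecting an index.}
Let $g$ minimize $R$ on $\{\Phi=\alpha\}$.
For each $j$ we have $\Phi(0)<\alpha\le\Phi(g^j)$, so the segment from $0$ to $g^j$ meets $\{\Phi=\alpha\}$.
By convexity,
\begin{align}\label{e.upper}
	R(g)\le\varphi(a_j),\qquad j=1,\dots,n.
\end{align}
Let $i$ maximize $b_ie^{g_i}$, so that $g_i\ge a_i-\log n$.
Lemma~\ref{l.strong} gives
\begin{align*}
	R(g)\ge\varphi(a_i)+\mu_i(g_i-a_i)+\tfrac12Q(g-g^i).
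\end{align*}
Comparing with \eqref{e.upper}, we get $Q(g-g^i)\le2\mu_i\log n$.
Thus $g_i-g_j$ differs from $g^i_i-g^i_j$ by at most $C\sqrt{\mu_i}$.
By Lemma~\ref{l.peak} and \eqref{e.mu},
\begin{align}\label{e.gap}
	g_i-g_j\ge c\mu_i\qquad\text{for all }j\ne i.
\end{align}
This proves the inequality in Theorem~\ref{t.break}(a).
It also gives $a_i-g_i\le Ce^{-c\sqrt\alpha}$.
On the other hand, $\varphi(g_i)\le R(g)\le\varphi(a_j)$, so $g_i\le a_j$ for every $j$.
Hence $\log(b_j/b_i)\le Ce^{-c\sqrt\alpha}$, which for large $\alpha$ forces $b_i=\max_jb_j$.

\smallskip
\noindent\emph{Step 2: bounding the multiplier.}
Since $R$ is $C^1$, we have $\nabla R(g)=\mu\nabla\Phi(g)$ for some $\mu\in\R$.
Let $w$ be the minimizer that corresponds to $g$, and set $\chi(s):=\Phi(g(sw))$.
The function $\chi$ is convex by \eqref{e.FK} and H\"older's inequality, so $\chi'(1)\ge\alpha-\Phi(0)$.
Pairing the equation $w=\sum_j\partial_jR(g)\,\nabla g_j(w)$ with $w$ gives $2R(g)=\mu\chi'(1)$.
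By \eqref{e.mu} and \eqref{e.upper},
\begin{align}\label{e.mult}
	0<\mu\le\frac{2\varphi(a_i)}{\alpha-\Phi(0)}\le\frac{2a_i\,\mu_i}{\alpha-\Phi(0)}\le3\mu_i.
\end{align}

\smallskip
\noindent\emph{Step 3: one minimizer per index.}
Suppose that two minimizers $g,g'$ select the same index $i$.
Let $\mu,\mu'$ be their multipliers and set $z:=g-g'$.
The bound \eqref{e.gap} holds on the whole segment between them.
The Hessian of $\Phi$, evaluated on $z$, is the variance of $z_j$ under the probability weights proportional to $b_je^{g_j}$.
On the segment it is at most
\begin{align*}
	Ce^{-c\mu_i}\sum_{j}(z_j-z_i)^2\le Ce^{-c\mu_i}Q(z).
\end{align*}
Since $\Phi(g)=\Phi(g')$, Taylor's formula bounds both $|\nabla\Phi(g)\cdot z|$ and $|\nabla\Phi(g')\cdot z|$ by $Ce^{-c\mu_i}Q(z)$.
Lemma~\ref{l.strong} and \eqref{e.mult} now give
\begin{align*}
	Q(z)\le\big(\nabla R(g)-\nabla R(g')\big)\cdot z
	=\mu\nabla\Phi(g)\cdot z-\mu'\nabla\Phi(g')\cdot z
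	\le C\mu_ie^{-c\mu_i}Q(z).
\end{align*}
For large $\alpha$ this forces $Q(z)=0$, so all coordinates of $z$ are equal.
The identity $\Phi(g)=\Phi(g')$ then gives $z=0$.
This proves Part (a).

For Part (b), there are at most two minimizers by Part (a), and there is at least one.
Its reflection is a minimizer that selects the other index, so there are exactly two.

\appendix

\section{Convergence of the polymer}

The following is a version of the intermediate disorder limit of Alberts, Khanin, and Quastel \cite{AKQ14}.

\begin{lem}\label{l.conv}
Under \eqref{e.scaling}, the weights can be coupled with $\xi$ so that $\widehat Z_{ab}\to Z_\e(y,x)$ in $L^2$ whenever $N\to\infty$, $\delta a\to y\ge0$, and $\delta b\to x\ge0$.
\end{lem}

\begin{proof}
Place the vertex $(i,j)$ at $(t,z):=(\delta^2(i+j),\delta(i-j))$.
The source then converges to $(0,y)$ and the sink to $(T,x)$.
Let $\gamma_{ij}$ be the standard Gaussian obtained by integrating $(2\delta^3)^{-1/2}\xi$ over the cell $[t,t+\delta^2)\times[z-\delta,z+\delta)$.
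Realize $u_{ij}$ as a decreasing function of $\gamma_{ij}$, and write
\begin{align*}
	(\theta-1)/u_{ij}=1+\sqrt{\e\delta/2}\;\til\gamma_{ij}.
\end{align*}
The variable $\til\gamma_{ij}$ has mean $0$ and variance $1$, and it is asymptotically Gaussian.
Since the coupling is monotone, $\rho:=\E[\gamma_{ij}\til\gamma_{ij}]\to1$.

The factors at the two ends of the path are independent of the others and tend to $1$ in $L^2$, so we drop them.
Expand the remaining product in powers of $\til\gamma$.
If $\til\gamma$ is replaced by $\gamma$, the term of degree $\ell$ becomes $\e^{\ell/2}\mathsf I_\ell(f^N_\ell)$, where $\mathsf I_\ell$ is the multiple Wiener integral.
The step function $f^N_\ell$ is defined like $f_\ell$ in \eqref{e.series}, with $\hk$ replaced by the transition probability of the simple random walk divided by $2\delta$.
The replacement changes this term by $\e^{\ell/2}\norm{f^N_\ell}(2-2\rho^\ell)^{1/2}$ in $L^2$.

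Each discrete kernel is at most $C(\Delta t)^{-1/2}$, where $\Delta t$ is its time increment.
Hence $(f^N_\ell)^2\le C^{\ell+1}f^N_\ell\prod(\Delta t)^{-1/2}$.
Summing over space first and then over time gives $\norm{f^N_\ell}^2\le C^{\ell+1}/\Gamma(\frac{\ell+1}2)$.
The same inequality shows that chains with a short time increment or a distant point contribute uniformly little to this norm.
On the remaining chains, the local central limit theorem gives uniform convergence to $f_\ell$.
Thus $f^N_\ell\to f_\ell$ in $L^2$.
Since $Z_\e(y,x)=\sum_\ell\e^{\ell/2}\mathsf I_\ell(f_\ell)$, dominated convergence in $\ell$ finishes the proof.
\end{proof}

\section{The LDP with several starting points}

For one starting point, the next lemma is contained in \cite[Proposition~1.7]{LT21}.
The proof follows the usual approach through the chaos expansion; see \cite{HW15,LT21}.

\begin{lem}\label{l.ldp}
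The matrix $(Z_\e(y_i,x_j))$ satisfies the weak LDP with speed $\e^{-1}$ and the lower semicontinuous rate function $M\mapsto\inf\{\frac12\norm{w}^2:M(w)=M\}$.
In particular, \eqref{e.local} holds.
\end{lem}

\begin{proof}
Let $P_k$ be the projection onto the first $k$ vectors $e_1,\dots,e_k$ of an orthonormal basis of $H$.
For each entry, set
\begin{align*}
	Z^k_\e:=\sum_{\ell\le k}\e^{\ell/2}\,\mathsf I_\ell(P_k^{\otimes\ell}f_\ell),
	\qquad
	M^k(w):=\sum_{\ell\le k}\langle P_k^{\otimes\ell}f_\ell,w^{\otimes\ell}\rangle.
\end{align*}
Then $Z^k_\e$ is a polynomial in $\e$ and in the Gaussians $\sqrt\e\,\mathsf I_1(e_1),\dots,\sqrt\e\,\mathsf I_1(e_k)$.
At $\e=0$ this polynomial is $M^k$.
By the contraction principle, $Z^k_\e$ satisfies the LDP with rate function $R^k(M):=\inf\{\frac12\norm{w}^2:M^k(w)=M\}$.

Fix $L>0$ and take $p:=L/\e\ge2$.
Hypercontractivity gives
\begin{align*}
	\E\big[|Z_\e-Z^k_\e|^p\big]^{1/p}
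	\le\sum_{\ell}L^{\ell/2}\,\norm{\mathsf I_\ell(f_\ell-1_{\{\ell\le k\}}P_k^{\otimes\ell}f_\ell)}_{L^2(\P)}.
\end{align*}
The right side does not depend on $\e$, and it tends to $0$ as $k\to\infty$ by \eqref{e.series}.
By Markov's inequality, for each $r>0$ we get $\P(|Z_\e-Z_\e^k|>r)\le e^{-L/\e}$ once $k$ is large.
So the $Z^k_\e$ are exponentially good approximations.
By \cite[Theorem~4.2.16]{DeZ98}, the weak LDP holds with rate function $\sup_{r>0}\liminf_k\inf_{B_r(M)}R^k$.
This is the stated function, because $M^k\to M$ uniformly on bounded subsets of $H$ and $w\mapsto M(w)$ is weakly sequentially continuous.
\end{proof}

\section{The range of the transfer matrix}

\begin{lem}\label{l.dense}
For every grid, the set $\{M(w):w\in H\}$ is dense in the totally positive matrices.
\end{lem}

\begin{proof}
Let $S_t(Y,X)$ be the closure of this set when the time horizon is $t$.
We first claim that, for every finite set $X'$ and every positive diagonal matrix $D$,
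\begin{align}\label{e.semigroup}
	S_s(Y,X')\,D\,S_t(X',X)\subset S_{s+t}(Y,X).
\end{align}
Concatenate potentials $w_1$ and $w_2$ in time, and add $\psi(x)/r$ during $[s,s+r]$, where $\psi$ is continuous with compact support.
As $r\to0$, dominated convergence in \eqref{e.FK} shows that the kernel tends to $\int K_{w_1}(y,z)e^{\psi(z)}K_{w_2}(z,x)\d z$.
Now let $e^{\psi}$ approximate $\sum_jD_{jj}\delta_{x_j'}$ on larger and larger intervals, while staying bounded by $1$ outside them.
By \eqref{e.gauss}, this gives \eqref{e.semigroup}.

Next, take a union of thin closed tubes around straight segments in $[0,t]\times\R$.
Let $w=-L$ on the part of $[0,t]\times[-L,L]$ outside the tubes, and $w=0$ elsewhere.
As $L\to\infty$, $K_w$ converges to the heat kernel killed on leaving the tubes.
The segments from $(0,x_j)$ to $(t,x_j)$ give a positive diagonal matrix in $S_t(X,X)$.
Adding the segment from $(0,x_j)$ to $(t,x_{j\pm1})$ creates exactly one more positive entry, in position $(j,j\pm1)$.

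By \eqref{e.semigroup}, for every $t$ the set $S_t(X,X)$ contains all finite products of positive diagonal matrices and nonnegative elementary bidiagonal matrices.
By the theorems of Loewner and Whitney (see \cite{FZ00}), such products are dense in the square matrices with nonnegative minors.

By time reversal, assume that $n\le m$.
Tubes from $y_i$ to $x_i$, $i\le n$, give a matrix $(D\ \ 0)\in S_{T/2}(Y,X)$ with $D$ positive and diagonal.
A totally positive matrix $M$ is the product of $(D\ \ 0)$ and the $m\times m$ matrix obtained from $D^{-1}M$ by appending zero rows.
The latter has nonnegative minors, so $M\in S_T(Y,X)$ by \eqref{e.semigroup}.
\end{proof}

\end{document}
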